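# Instanton Homology as Twisted Heegaard Floer Homology

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The Floer homology of two curves in a surface can be found by counting lunes, and de Silva, Robbin and Salamon [DRS] proved that this count agrees with Floer's analytic theory. For the two curve systems of a Heegaard diagram the corresponding invariant is Heegaard Floer homology, which can be computed from lunes and rectangles [SW]. Floer's instanton homology has lacked a description by curves in a surface. Kronheimer and Mrowka conjectured [KM1, Conjecture 7.24] that sutured instanton homology $SHI$ is isomorphic to Juhász's sutured Floer homology $SFH$ with complex coefficients. In this paper we express $SHI$ in terms of the Heegaard Floer complex. Our formula contains a correction term which is absent from the conjecture. The only hypothesis is the following.

> **(H)** *$M$ is a connected balanced sutured manifold.*

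Let $p_1,\dots,p_r$ be a basis of the free abelian group $P:=H_2(M;\mathbb Z)$, with dual basis $e^1,\dots,e^r$. Counting triple points of closed surfaces defines the **triple intersection form** $\mu_M\in\Lambda^3P^*$. Let $\underline C(M)$ be the sutured Floer complex with totally twisted coefficients, oriented as in [AM]. It is a complex of free $\mathbb C[P]$-modules. For an odd form $\eta\in\Lambda^{\ge3}P^*\otimes\mathbb C$ define
$$
K_\eta:=\Bigl(\mathbb C[[x_1,\dots,x_r]]\otimes\Lambda^*P^*,\ \bigl(\textstyle\sum_i x_ie^i+\eta\bigr)\wedge\Bigr),\qquad
SFH(M;\eta):=H\bigl(\underline C(M)\otimes_{\mathbb C[P]}K_\eta\bigr),
$$
where $p_i$ acts by $\exp(x_i)$. The Koszul complex $K_0$ resolves the trivial module, so $SFH(M;0)=SFH(M;\mathbb C)$.

**Theorem 1.1.** *There is a complex number $\kappa$ such that every $M$ satisfying (H) has*
$$
\dim SHI(M)=\dim SFH(M;\kappa\mu_M).
$$

*Proof.* See Section 8.

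**Corollary 1.2.** *The Kronheimer–Mrowka conjecture holds whenever $\mu_M=0$. In particular:*

**(i)** *$\dim KHI(L)=\dim\widehat{HFL}(L;\mathbb C)$ for every link $L$ in a rational homology sphere.*

**(ii)** *$\dim I^\sharp(Y;\mathbb C)=\dim\widehat{HF}(Y;\mathbb C)$ for every closed connected oriented three-manifold whose triple cup product vanishes, for example when $b_1(Y)\le2$.*

*Proof.* Apply Theorem 1.1 to the link exterior and to the complement of a ball in $Y$. In the first case the triple intersection numbers can be computed in the rational homology sphere, where they vanish. ∎

We do not compute $\kappa$. Thus for $\mu_M\ne0$ the theorem turns the conjecture into a statement about the Heegaard Floer complex, but does not decide it.

The conjecture has been verified for various families of manifolds, see for example [ABDS]. The closest general results are due to Baldwin, Li and Ye [BLY, Theorem 1.1] and to Li and Ye [LY]. We use both.

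> **(F)** *The dimension of $SHI(M)$ is at most the number of generators of any admissible Heegaard diagram of $M$. The Euler characteristics of $SHI(M)$ and $SFH(M)$ agree up to sign.*

Baldwin, Li, Sivek and Ye have announced an axiomatic approach to the conjecture. Our proof is also axiomatic and draws on several known ideas. Instanton categories of three-manifolds with boundary go back to Donaldson and Fukaya [Fu], and chain level eigenspaces are treated in [TY]. Computing Heegaard Floer homology by arc slides is due to Lipshitz, Ozsváth and Thurston [LOT] and to Auroux [A]. The Heegaard Floer category of a disc was determined in [DJL].

Part I constructs, for each of the two Floer theories, a category of curve systems and arc systems in a surface. Part II shows that the two categories become equivalent on an abelian covering, and that the equivalence is unique. Part III measures the failure of this equivalence to descend, and identifies it with a multiple of $\mu_M$.

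**Conventions.** Categories are $\mathbb Z/2$-graded dg or $A_\infty$ categories over a field of characteristic zero. Functors, modules and group actions are understood in the derived sense. We write $\hom$ for the morphism complex and $\mathrm{Hom}$ for its total cohomology. The symbol $\simeq$ means isomorphic up to a shift.

# I. Curves and Arcs

## 2. Cut Systems

Let $\Sigma$ be a compact connected oriented surface with nonempty boundary and fix $k\ge1$.

**Definition 2.1.** A **cut system** is a set $\alpha$ of $k$ disjoint simple closed curves that are independent in $H_1(\Sigma;\mathbb Z/2)$, taken up to isotopy. A choice of **signs** is a map $\epsilon:\alpha\to\mathbb Z/2$. A **triad** consists of three cut systems $\gamma\cup\{\delta_i\}$, $i=0,1,2$, where the $\delta_i$ lie in a one-holed torus disjoint from $\gamma$ and any two of them meet once. The sutured manifold of the diagram $(\Sigma,\alpha,\beta)$ is denoted by $M_{\alpha\beta}$.

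**Theorem 2.2.** *Let $\mathrm F$ be either $SFH(\,\cdot\,;\mathbb C)$ or $SHI$. There is a pretriangulated category $\mathcal B(\Sigma)$ with objects $L(\alpha,\epsilon)$, defined up to $\simeq$, that has the following properties.*

**(B1)** *$\dim\mathrm{Hom}(L(\alpha,0),L(\beta,0))=\dim\mathrm F(M_{\alpha\beta})$.*

**(B2)** *Suppose that, after handleslides, some curve $z\in\alpha$ is disjoint from $\beta$ and independent of $\beta$ modulo two. Then for all signs there are no morphisms between the two objects, in either direction.*

**(B3)** *Given a triad and signs on $\gamma,\delta_0,\delta_1$, there is a sign on $\delta_2$ for which the three objects form an exact triangle, up to shifts. The cyclic direction of the arrows is determined by the orientation of the one-holed torus.*

**(B4)** *A diffeomorphism $\phi$ fixing $\partial\Sigma$ induces an autoequivalence taking $L(\alpha,\epsilon)$ to $L(\phi\alpha,\epsilon\circ\phi^{-1})$.*

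*Proof for $SFH$.* Attach cylindrical ends to $\Sigma$, fix a primitive of an area form, and represent each cut system by exact curves. Then every multi-diagram is admissible. Equip the product torus in $\mathrm{Sym}^k\Sigma$ with its Lie group Pin structure and the local system with holonomies $(-1)^\epsilon$. The polygon maps define an $A_\infty$ category, and we take twisted complexes.

Properties (B1) and (B4) express the definition and invariance of $SFH$; see [J, AM]. In (B2), admissibility can be achieved by winding $\beta$ along curves that miss $z$, and the resulting diagram has no generators. Property (B3) is the model computation behind the surgery triangle; see [OS, §4], and [AM] for signs. Two triangles contribute to the product of consecutive top generators, and they cancel for exactly one choice of the last sign. The triple products are then units. ∎

*Proof for $SHI$.* Glue a connected surface of genus at least two to $\partial\Sigma$ to obtain a closed surface $\bar\Sigma$, with a base point outside $\Sigma$. Let $R$ be a pointed closed surface of genus $g_R:=g(\bar\Sigma)-k\ge2$. A **body** is a compact connected oriented three-manifold with boundary $\bar\Sigma\sqcup-R$, together with a one-manifold $\omega$ whose boundary consists of the two base points. It carries the $SO(3)$-bundle with $w_2$ dual to $\omega$. Gluing two bodies gives a closed manifold $Y_{ab}:=-a\cup b$. Its bundle is admissible because it is nontrivial on $R$. The proof has four steps.

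**Step 1.** *The bodies are the objects of a cohomologically unital $A_\infty$ category in which $\hom(a,b)$ is the instanton complex of $Y_{ab}$ over $\mathbb C$.*

Let $D$ be a polygon with $2d+2$ sides. Form $X_{a_0\dots a_d}$ from $D\times(\bar\Sigma\sqcup -R)$ by attaching $[0,1]\times a_i$ along alternate sides. This is a cobordism from $\bigsqcup_iY_{a_{i-1}a_i}$ to $Y_{a_0a_d}$. An arc in $D$ joining the $i$th and $j$th of these sides determines a separating hypersurface $Y_{a_ia_j}$. The collections of disjoint hypersurfaces that are not boundary parallel index the faces of the associahedron.

Choose inductively a family of broken metrics and regular perturbations over the associahedron, which restricts on each face to the product of the earlier choices. We apply the construction of [KM2, §3.9 and §5.1]. It assigns to such a family a count of isolated instantons, whose commutator with the differential is the signed sum of the counts for the boundary faces. For a face along which the metric is broken, the count is the composite of the counts for the pieces. These identities are the $A_\infty$ relations. There are no reducibles, since every piece contains $R$.

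To fix signs, choose a reference connection on each $Y_{ab}$. The moduli spaces on $X_{abc}$ are then oriented by a graded determinant line $\ell_{abc}$. Gluing gives coherent isomorphisms $\ell_{abc}\otimes\ell_{acd}\cong\ell_{bcd}\otimes\ell_{abd}$. Fix one body $o$. Then $\ell_{abc}\cong\ell_{oab}\otimes\ell_{obc}\otimes\ell_{oac}^{-1}$. Hence tensoring the complex of $Y_{ab}$ with $\ell_{oab}$ orients all the operations coherently and gives them the correct parity.

The relative invariant of $[0,1]\times a$ is a cohomological unit, because gluing this manifold to $X_{aab}$ or $X_{baa}$ gives a product.

**Step 2.** *In the idempotent completion each body $a$ has a summand $L(a)$ such that $\mathrm{Hom}(L(a),L(b))$ is the generalized $(2g_R-2,2)$-eigenspace of the operators $(\mu(R),\mu(\mathrm{pt}))$. This space vanishes if $R$ compresses in $Y_{ab}$ along a nonseparating curve.*

The three copies of $R$ are homologous in $X_{abc}$. So both operators satisfy $\mu(xy)=\mu(x)y=x\mu(y)$. Hence the component of the unit in the eigenspace is an idempotent, and these idempotents commute with all morphisms. They define the summands $L(a)$, and they split exact triangles.

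By [KM1, Corollary 7.2], if a class with odd $w_2$ is represented by a connected surface of genus $g\ge1$, then its eigenvalues have modulus at most $2g-2$. This gives the last assertion.

**Step 3.** *Let $a_0,a_1,a_2$ be bodies obtained by filling one torus boundary along three slopes that pairwise meet once. Suppose they carry the same $\omega$, except that the core is added in one of the fillings. Then they form an exact triangle.*

Order the fillings as in Floer's surgery triangle. The traces of the first two surgeries are four-manifolds bounded by $Y_{a_0a_1}$ and $Y_{a_1a_2}$, and they define cocycles $f_0,f_1$. The trace of both surgeries contains a three-sphere that splits off $\overline{\mathbb{CP}}{}^2$ with a nontrivial bundle. We use the following facts from Scaduto's proof of the triangle [S, Theorem 2.1 and §5].

- Families of metrics broken along this sphere contribute zero, by an index count.
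- For closed manifolds, a path from a metric broken along the middle three-manifold to one broken along the sphere gives a null homotopy of the composite of the two surgery maps. The resulting three-term total complex is acyclic.

A path of this kind on the trace of both surgeries gives a primitive $h$ of $m_2(f_1,f_0)$. Thus $f_0,f_1,h$ define a twisted complex on $a_0\oplus a_1\oplus a_2$. Apply $\hom(b,\cdot)$ for an arbitrary body $b$. Capping off the end $Y_{a_ia_{i+1}}$ of $X_{ba_ia_{i+1}}$ gives the surgery cobordism from $Y_{ba_i}$ to $Y_{ba_{i+1}}$. So $m_2(f_i,\cdot)$ is the surgery map.

The homotopy $m_3(f_1,f_0,\cdot)\pm m_2(h,\cdot)$ comes from a path of broken metrics on the composite cobordism. This path starts at a metric broken along $Y_{ba_1}$ and ends at one broken along the sphere. Since spaces of metrics are contractible, a two-parameter family joins it to Scaduto's path and keeps these two end conditions. The family identifies the two total complexes. Hence $\hom(b,\cdot)$ of our twisted complex is acyclic for every $b$. This proves Step 3.

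**Step 4.** *We prove the theorem.*

Attach two-handles to $\bar\Sigma\times[0,1]$ along $\alpha$ and identify the new boundary with $R$. Choose $\omega$ so that it meets the compressing discs with parities $\epsilon$. Let $L(\alpha,\epsilon)$ be the summand of this body given by Step 2.

To see that the choices do not matter, apply Step 3 to a nonseparating curve $\delta$ pushed in from $R$. In the filling along the surface framing $R$ compresses, so this summand is zero. Adding the core in this filling shows that a Dehn twist about $\delta$ does not change the object. Adding it in the original filling then shows that replacing $\omega$ by $\omega+\delta$ does not change it either. These two operations relate all choices.

For $\epsilon=0$ take $\omega$ to be vertical. Then $Y_{ab}$ is a closure of $M_{\alpha\beta}$, and (B1) is the definition of $SHI$ in [KM1, §7]. In (B2) the curve $z$ compresses $R$, so Step 2 applies. Property (B3) follows from Step 3, with the core added in the filling along $\delta_2$. Property (B4) follows by reparametrizing the boundaries of the bodies. This proves Theorem 2.2. ∎

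## 3. Arc Systems

**Definition 3.1.** A **marked surface** is a compact connected oriented surface $S$ with a nonempty finite set of boundary points, called **stops**, which meets every boundary circle. The stops divide $\partial S$ into **marked intervals**.

A **system** consists of $k$ disjoint embedded components, taken up to isotopy. Each component is a closed curve or an arc ending in marked intervals, and the closed curves are independent modulo two. A **chord** $x\to y$ is a positively oriented segment of a marked interval from an endpoint of $x$ to an endpoint of $y$. A system is

- **acyclic** if it has no closed chain of chords;
- a **forest** if it consists of arcs, and these form a graph without cycles on the set of marked intervals;
- **null** if some of its arcs, together with segments of marked intervals, bound an embedded disc containing no other arc.

Forests are acyclic. A **tripod** is an embedded letter Y ending in three different marked intervals. Its neighborhood has three sides, with chords $x\to y\to z\to x$.

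Given two systems $X,Y$, slide the endpoints of $X$ forward past those of $Y$. A **generator** for $(X,Y)$ is a set of $k$ intersection points that uses each component once. Suppose that $X$ and $Y$ are acyclic subsets of one collection of disjoint arcs. Then a generator is a bijection $X\to Y$ which either fixes an arc or moves it along a specified chord.

**Theorem 3.2.** *For each theory $\mathrm F$ there is a pretriangulated category $\mathcal W$ over a field $\mathbb K\cong\mathbb C$, with an object for each acyclic system, such that the following holds.*

**(W1)** *If $X$ consists of arcs and $(X,Y)$ has $j\le1$ generators, then $\dim\mathrm{Hom}(X,Y)=j$. In general, $\dim\mathrm{Hom}(X,Y)=\dim\mathrm F(M_{\hat X\hat Y})$ for the closures defined below, with $\hat X$ at a higher level than $\hat Y$.*

**(W2)** *Let $x\to y\to z\to x$ be the sides of a tripod disjoint from $\gamma$. If each of $\gamma\cup x$, $\gamma\cup y$, $\gamma\cup z$ is acyclic or null, they form an exact triangle in this order. Null systems are read as zero.*

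**(W3)** *Let a closed curve $\delta$ meet an arc $x$ once, both being disjoint from $\gamma$. If the systems $\gamma\cup\delta$, $\gamma\cup x$, $\gamma\cup\tau_\delta x$ are acyclic, they form an exact triangle in some order.*

**(W4)** *Each diffeomorphism $\phi$ fixing $\partial S$ induces an autoequivalence taking $X$ to $\phi X$.*

*Proof.* We adapt the localization method of Abouzaid and Seidel; see [GPS]. The proof has three steps.

**Step 1.** *Construction of $\mathcal W$.*

In each marked interval choose disjoint segments, numbered $1,2,\dots$ in the positive direction. Form $\Sigma_N$ by attaching to $S$, for each $\ell\le N$, a connected surface $\Pi_\ell$ of large genus along all the segments numbered $\ell$. A **closure of level $\ell$** of a system is a cut system obtained by closing up its arcs with disjoint arcs in $\Pi_\ell$ whose complement is connected.

If the genus is large enough, then every system has closures of every level. Moreover, the three systems in (W2) or (W3) have closures that form a triad. For (W2), join the three legs at a point of $\Pi_\ell$, in the cyclic order for which the neighborhood of the resulting graph is a one-holed torus.

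Let $\mathcal B$ be the ultraproduct of dg models of the categories $\mathcal B(\Sigma_N)$ over a nonprincipal ultrafilter on $\mathbb N$. It is linear over an ultrapower $\mathbb K$ of $\mathbb C$, which is isomorphic to $\mathbb C$ as a field. It contains the closures of all levels and satisfies (B1)–(B4).

Replacing $\mathcal B$ by its opposite if necessary, we fix the direction in (B3) as follows. Slide an endpoint of $x$ forward past an endpoint of $y$. Then the cone of the arrow from $x$ to $y$ is the smoothing that joins these endpoints by a short arc. In the Heegaard Floer case we orient $M_{\alpha\beta}$ so that $\hom(L(\alpha,0),L(\beta,0))$ is its Floer complex.

Let $\mathcal O\subset\mathcal B$ consist of the signed closures, with the morphisms from a lower to a higher level deleted. Let $\mathcal N\subset\mathrm{Tw}\,\mathcal O$ consist of the objects that receive no morphisms from any closure of sufficiently high level. Define $\mathcal W:=\mathrm{Tw}\,\mathcal O/\mathcal N$.

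**Step 2.** *Let $X_\ell,X_j$ be closures of an acyclic system, of levels $\ell>j$, with sign zero on its closed curves. There is a morphism $X_\ell\to X_j$ whose cone in $\mathcal B$ is orthogonal to all closures of level outside $[j,\ell]$.*

Move the arcs from level $j$ to level $\ell$ one at a time, moving the target of each chord before its source. Each intermediate collection is a cut system. At each stage the old and the new curve meet once. The third curve $z$ of their triad meets $S$ in two short arcs, which run along $\partial S$ between the levels $j$ and $\ell$. So (B3) gives a morphism whose cone contains $z$, and (B2) gives the orthogonality. The composite of these morphisms has the required property.

**Step 3.** *We prove the theorem.*

By Step 2 all such closures of $X$ agree in $\mathcal W$ up to $\simeq$. This defines the object $X$. Choose morphisms $X_{\ell+1}\to X_\ell$ as in Step 2. They are invertible in $\mathcal W$, and the functor $\varinjlim\mathrm{Hom}(X_\ell,\cdot)$ vanishes on $\mathcal N$. Hence this functor is $\mathrm{Hom}_{\mathcal W}(X,\cdot)$. On a closure $\hat Y$ the direct system is constant once $\ell$ exceeds the level of $\hat Y$. So (B1) gives the second assertion of (W1).

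If $X$ consists of arcs, then the diagram has no periodic domains and is admissible. The first assertion of (W1) is then clear for $SFH$, and follows from (F) for $SHI$.

For a null system, the band sum of the closed up sides of the disc lies in $\Pi_\ell$. So its closures belong to $\mathcal N$ by (B2). Now (W2) and (W3) follow from (B3), and (W4) follows from (B4). This proves Theorem 3.2. ∎

From now on $\mathcal W$ denotes the Heegaard Floer category, and a prime indicates the instanton counterpart of a category or an object.

# II. Rigidity

## 4. Trees

**Definition 4.1.** Let $\mathcal C,\mathcal C'$ be pretriangulated categories generated by families of **marked objects** $x,x'$ with the same index set. An equivalence $F:\mathcal C\to\mathcal C'$ is **marked** if $Fx\simeq x'$ for all marked $x$. The pair $(\mathcal C,\mathcal C')$ is **rigid** if a marked equivalence exists, is unique up to $\simeq$, and satisfies $\mathrm{Hom}(F,F)=\mathbb K$.

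**Lemma 4.2.** *Fix a locally finite oriented tree in which every vertex is a source or a sink. Suppose the marked objects of $\mathcal C$ are partitioned into families that generate subcategories $\mathcal C_v$ indexed by the vertices. Suppose that nonzero morphisms between distinct $\mathcal C_v$ occur only in the direction of edges.*

*For each edge $e:v\to w$, let the marked objects of $\mathcal C_v$ be divided into **active** and **inactive** ones. For active $x$, let $f_x:x\to e(x)$ be a morphism to a marked object of $\mathcal C_w$, with $x\mapsto e(x)$ injective. Assume the following.*

**(a)** *Inactive objects have no morphisms to $\mathcal C_w$. Morphisms between active and inactive objects vanish in one of the two directions.*

**(b)** *Composition with $f_x$ gives isomorphisms $\mathrm{Hom}(e(x),y)\to\mathrm{Hom}(x,y)$ for $y\in\mathcal C_w$, and $\mathrm{Hom}(z,x)\to\mathrm{Hom}(z,e(x))$ for active $z$.*

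*Let $\mathcal C_e$ be generated by the objects $e(x)$. Assume that $\mathcal C'$ satisfies the same hypotheses with the same indexing. If all pairs $(\mathcal C_v,\mathcal C'_v)$ and $(\mathcal C_e,\mathcal C'_e)$ are rigid, then so is $(\mathcal C,\mathcal C')$.*

*Proof.* By (a) and (b), the bimodule of morphisms from $\mathcal C_v$ to $\mathcal C_w$ is represented by a functor $E_e:\mathcal C_v\to\mathcal C_w$. This functor kills the inactive objects and is fully faithful on the active ones. By (a) it is the Verdier quotient $\mathcal C_v\to\mathcal C_e$ by the inactive objects, followed by the inclusion.

The category $\mathcal C$ is glued from the $\mathcal C_v$ along these bimodules, in the sense of [KL, §4]. No two edges are composable. Hence a marked equivalence is the same as a family of marked equivalences $F_v$ together with isomorphisms $\theta_e:F_wE_e\to E'_eF_v$. Its endomorphism complex is the fiber of the difference map
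$$
\prod_v\hom(F_v,F_v)\longrightarrow\prod_e\hom(F_wE_e,E'_eF_v).\tag{1}
$$

Now $F_v$ descends and $F_w$ restricts to marked equivalences $\bar F_v,\bar F_w:\mathcal C_e\to\mathcal C'_e$. The factor of $e$ in (1) is $\hom(\bar F_w,\bar F_v)$. By rigidity, its cohomology is spanned by an isomorphism of some parity.

On a tree we can shift the $F_v$ so that all these parities are even, uniquely up to a common shift. Then the $\theta_e$ exist and are unique up to scalars, which can be absorbed by automorphisms of the $F_v$. Finally, on cohomology (1) is the cellular cochain complex of the tree, so $\mathrm{Hom}(F,F)=\mathbb K$. This proves Lemma 4.2. ∎

## 5. Discs

A **chart** is a pair $(K,D)$ of the following kind. The set $D\subset S$ is a marked disc whose marked intervals lie in distinct marked intervals of $S$. The set $K$ consists of at most $k$ disjoint **frozen** arcs that miss $D$. Each frozen arc joins two different marked intervals. It either comes first in both of them or comes last in both of them, relative to $D$ and to the other frozen arcs.

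We identify a system $X$ of $k-|K|$ arcs in $D$ with $K\cup X$. A frozen arc is a source or a sink for chords, so every generator fixes it. Thus frozen arcs do not affect any count of generators. A system of arcs in a disc is either a forest or null.

**Lemma 5.1.** *In (W2), assume that the arcs $\gamma\cup x\cup y$ form a graph without cycles, or that they lie in a chart and do so after the frozen arcs are removed. Then the space of morphisms from each of the three objects to the next has dimension one. The third object is the cone of any nonzero morphism in this space.*

*Proof.* A generator for $(\gamma\cup x,\gamma\cup y)$ consists of a chain of chords from $x$ to $y$ and of fixed arcs. In a graph without cycles this chain stays in the common marked interval of $x$ and $y$, where their endpoints are adjacent. So there is exactly one generator. Likewise each of the three objects has $\mathrm{End}=\mathbb K$. The map in the triangle is nonzero, since otherwise the third object would be decomposable. The hypothesis is cyclically symmetric. ∎

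**Proposition 5.2.** *Let $(K,D)$ be a chart. Let $\mathcal T$ be a set of at least $k-|K|$ disjoint arcs in $D$ that form a spanning tree on its marked intervals. Mark the subsets of $\mathcal T$ with $k-|K|$ elements. The subcategories of $\mathcal W,\mathcal W'$ that they generate form a rigid pair and contain all forests $X$ in $D$. The marked equivalence satisfies $FX\simeq X'$ for these forests.*

*Proof.* The proof has two steps.

**Step 1.** *We may assume that $\mathcal T$ is a fan, and it suffices to prove rigidity.*

Consider a tripod triangle in $D$. Either Lemma 5.1 applies, or one of the three systems is null and the other two objects are isomorphic. In both cases, if an equivalence satisfies $FX\simeq X'$ for two of the systems, then it does so for the third. Hence it suffices to show that all forests can be reached by tripod triangles from the null systems and the subsets of $\mathcal T$.

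Fix a marked interval $0$. The **fan** is the tree joining $0$ to all other marked intervals. If a forest is not contained in the fan, then one of its arcs that do not end at $0$ can be joined to $0$ in the complement of the forest. This gives a tripod whose other two systems have fewer such arcs. So every forest is reached from the fan.

If $\mathcal T$ is not the fan, it contains an arc $x$ from $0$ to an interval $i$ and an arc $y$ adjacent to $x$ at $i$. Replace $y$ by the third side $z$ of their tripod. This increases the number of arcs ending at $0$. A subset $\gamma\cup z$ of the new tree lies in a triangle with $\gamma\cup y$ and $\gamma\cup x$. These are subsets of $\mathcal T$, except that the second contains two parallel arcs and is null when $x\in\gamma$. By induction the subsets of the fan are reached from $\mathcal T$.

**Step 2.** *The pair generated by the fan is rigid.*

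Write the fan as $a_1\to a_2\to\dots\to a_p$. Consider the families of marked subsets whose intersection with $\{a_1,\dots,a_{i-1}\}$ is prescribed. We prove by descending induction on $i$ that each nonempty such family generates a rigid pair. A family with one member does, because $\mathrm{End}=\mathbb K$.

Otherwise apply Lemma 4.2 to a single edge $v\to w$, where $v$ consists of the members containing $a_i$. Call $I\cup a_i$ active if $a_{i+1}\notin I$, and set $e(I\cup a_i):=I\cup a_{i+1}$. Let $t$ be the third side of the tripod $a_i\to a_{i+1}\to t\to a_i$. By (W2) there is a morphism $I\cup a_i\to I\cup a_{i+1}$ with cone $I\cup t$. Its target is null in the inactive case.

Apart from frozen arcs, $t$ has a chord only to $a_i$ and receives one only from $a_{i+1}$. So (W1) gives
$$
\mathrm{Hom}(I\cup t,J)=0\ \text{ if }a_i\notin J,\qquad
\mathrm{Hom}(J,I\cup t)=0\ \text{ if }a_{i+1}\notin J.
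$$
This proves (b) and the first part of (a). There are no generators from active to inactive members, and none from $w$ to $v$. The pairs for $v$, $w$ and $e$ are rigid by induction. This proves Proposition 5.2. ∎

## 6. Bands

Let $S$ have genus $g$ and connected boundary. View it as a disc with $n=2g$ bands, and assume
$$
k\ge n.
$$
Write each band as $[0,m+1]\times[0,1]$, and put stops at both ends of the segments $\zeta_i:=\{i\}\times[0,1]$ for $1\le i\le m$. Here $m\ge k+3$ is large. Add further stops so that the corners of the bands lie in distinct marked intervals.

In each band define $u_i:=\{i+\frac12\}\times[0,1]$ for $0\le i\le m$. For $1\le i\le m$ let $s_i$ be the segment from $(i-\frac14,1)$ to $(i+\frac14,0)$. The chords among these arcs are
$$
u_0\leftarrow s_1\to u_1\leftarrow s_2\to u_2\leftarrow\cdots\leftarrow s_m\to u_m .
$$
Removing $(1,m)\times[0,1]$ from each band leaves a disc. Extend the arcs $u_0,u_m$ of all bands to a spanning tree of this disc. Let $\mathcal G$ consist of this tree and all the $u_i$ and $s_i$.

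Let $\mathbf i$ be a choice of an index $2\le i\le m-1$ in each band. Cutting along the corresponding $\zeta_i$ gives a disc $D_{\mathbf i}$. Deleting the corresponding $s_i$ from $\mathcal G$ gives a spanning tree of $D_{\mathbf i}$. Every $k$-element subset $I\subset\mathcal G$ lies in some $D_{\mathbf i}$.

Write $I\le J$ if $J$ can be obtained from $I$ by a sequence of generators. This is a partial order, since $\mathcal G$ has no closed chain of chords. Define
$$
d(I,J)\in H:=H_1(S)\cong\mathbb Z^n
$$
by counting, in each band, how often the sequence uses the chord $s_2\to u_2$. Choose $2\le i\le m-1$ with $s_i\notin I$. No chord enters $s_i$, so this count equals
$$
|J\cap E_i|-|I\cap E_i|,\qquad E_i:=\{u_2,s_3,u_3,\dots,u_{i-1}\}.\tag{2}
$$
Hence $d$ is well defined and additive.

By (W1), the full subcategory of $\mathcal W$ on the subsets $I$ has a model $\mathcal A$ with $\mathcal A(I,I)=\mathbb K$ and with $\mathcal A(I,J)=0$ unless $I\le J$. Define its **covering** $\tilde{\mathcal A}$ as follows. The objects are pairs $(I,h)$ with $h\in H$. The morphism complex from $(I,h)$ to $(J,h+d(I,J))$ is $\mathcal A(I,J)$, and all others are zero.

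The group $H$ acts freely with quotient $\mathcal A$. The projection $\pi:\mathrm{Tw}\,\tilde{\mathcal A}\to\mathcal W$ satisfies
$$
\mathrm{Hom}(\pi\tilde X,\pi\tilde Y)=\bigoplus_{h\in H}\mathrm{Hom}(\tilde X,h\tilde Y).\tag{3}
$$
We call $\tilde X$ a **lift** of $\pi\tilde X$. The same definitions apply to $\mathcal W'$.

**Theorem 6.1 (Rigidity).** *The pair $(\mathrm{Tw}\,\tilde{\mathcal A},\mathrm{Tw}\,\tilde{\mathcal A}')$, with marked objects $(I,h)$, is rigid.*

*Proof.* We prove a more general statement by induction on $j$. In each band after the $j$th, impose on $I$ one of the conditions
$$
s_2\in I;\qquad s_2\notin I;\qquad s_2\notin I,\ u_1\in I;\qquad s_2\notin I,\ u_2\in I.\tag{4}
$$
Take the $\mathbb Z^j$-covering defined by the first $j$ bands. We claim that the resulting pair is rigid. The theorem is the case $j=n$.

For $j=0$, freeze the arcs that are required to lie in $I$. There are at most $n\le k$ of them. Cut each band along $s_2$ in the first case and along $\zeta_2$ in the others. In the last two cases discard also the region between $\zeta_2$ and the frozen arc. This gives a chart in which the remaining arcs of $\mathcal G$ form a spanning tree. So Proposition 5.2 applies.

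Now let $j>0$ and consider the $j$th band. For $h\in\mathbb Z$ let $v_h$ consist of the objects with $j$th coordinate $h$ that contain $s_2$, and let $w_h$ consist of those that do not. Morphisms between these families run along the tree
$$
\cdots\to w_h\leftarrow v_h\to w_{h+1}\leftarrow v_{h+1}\to\cdots
$$
We check Lemma 4.2 for the edge $v_h\to w_h$, on which $d_j=0$. The other edge is symmetric, with $u_2$ in place of $u_1$.

Call $I\cup s_2$ active if $u_1\notin I$, and set $e(I\cup s_2):=I\cup u_1$. No chord leaves $u_1$, and this gives (a).

Let $t$ be the short arc around the stop $(2,0)$. Its chords are $s_1\to t$, $u_1\to t$, $t\to s_2$, $t\to u_2$. By (W2) there is a morphism $f:I\cup s_2\to I\cup u_1$ with cone $I\cup t$.

Suppose that $I\cup s_2\le J$ with $s_2\notin J$ and $d_j=0$. A generator for $(I\cup t,J)$ would move $t$ to $u_2$. It would thus give a generator for $(I\cup s_2,J)$ with $d_j=1$, which is impossible. So $\mathrm{Hom}(I\cup t,J)=0$.

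Next suppose that $J\cup s_2$ is active and that $J\cup s_2\le I\cup u_1$ with $d_j=0$. A generator for $(J\cup s_2,I\cup t)$ would move $s_2$ to $u_2$ and $s_1$ to $t$. Moving $s_1$ to $u_1$ instead again gives $d_j=1$. So $\mathrm{Hom}(J\cup s_2,I\cup t)=0$.

Hence $f$ induces the isomorphisms in (b) for these pairs. For all other pairs both sides vanish in the covering. The categories of the vertices and edges are given by the conditions (4), so they form rigid pairs by induction. This proves Theorem 6.1. ∎

Let $F$ be the marked equivalence. By uniqueness,
$$
Fh\simeq hF\qquad\text{for all }h\in H.\tag{5}
$$

**Remark 6.2.** In the Heegaard Floer case the covering has a geometric meaning. Represent the subsets $I$ by closures whose levels decrease along a linear extension of $\le$. Represent further systems at distinct lower levels. Then all holomorphic polygons stay in $\mathrm{Sym}^kS$, whose first homology is $H$, and $d$ records the homology classes of paths along chords. So $\tilde{\mathcal A}$ consists of the lifts of product Lagrangians to the maximal abelian covering of $\mathrm{Sym}^kS$. Since polygon maps respect homology classes, (3) is the usual splitting of a Floer complex by the homology classes of its generators.

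Call a forest $X$ **matched** if it has a lift $\tilde X$ such that $F\tilde X$ is a lift of $X'$, up to $\simeq$.

**Proposition 6.3.** *Fix a finite set $\mathfrak X$ of forests whose marked intervals do not meet the bands, and let $m$ be sufficiently large. Then $\phi X$ is matched for every diffeomorphism $\phi$ fixing $\partial S$ and every forest $X$ that belongs to $\mathfrak X$ or lies in some $D_{\mathbf i}$.*

*Proof.* The proof has three steps.

**Step 1.** *Forests in $D_{\mathbf i}$ are matched.*

By (2), the subcategory of $\mathcal A$ on the subsets lying in $D_{\mathbf i}$ lifts isomorphically to $\tilde{\mathcal A}$. The restriction of $F$ to this lift is marked. Apply Proposition 5.2.

**Step 2.** *Join an arc of a forest $X$ to an unused marked interval by a path in the complement of $X$. If the other two systems of the resulting tripod are matched, then so is $X$.*

We say that these two forests $A,B$ arise by **cutting** $X$. By Lemma 5.1 we may assume that $\mathrm{Hom}(A,B)=\mathbb K$. By (3) there is a nonzero morphism $\tilde A\to h\tilde B$ for exactly one $h$, and its cone is a lift of $X$. By (5), the image of this cone under $F$ projects to the cone of a nonzero morphism $A'\to B'$. This is $X'$ by Lemma 5.1.

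**Step 3.** *We prove the proposition.*

A **window** for a forest is a stretch of a band whose marked intervals are unused, and in which the forest consists of horizontal strands. Cut the top strand at the middle of a window. Each of the two new forests then has a window of about half the length with fewer strands. Hence a forest that has in each band a window with at most $N$ strands and length at least $2^{N+3}$ reduces by repeated cutting to forests in the discs $D_{\mathbf i}$.

For large $m$ this applies to the members of $\mathfrak X$. Next fix finitely many Dehn twists that, together with their inverses, generate the mapping class group. Let $\tau$ be one of these generators or inverses, and let $X$ be a forest in some $D_{\mathbf i}$. After an isotopy, $\tau X$ crosses each $\zeta_i$ a number of times that is bounded independently of $m$ and $X$. It has only $2k$ endpoints, so it has windows whose length grows linearly with $m$. Thus for large $m$ every such $\tau X$ reduces to forests in the discs.

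Cutting commutes with diffeomorphisms. So the proposition follows from Steps 1 and 2 by induction on the word length of $\phi$. ∎

Let $\mathcal D$ and $\mathcal D'$ be the module categories of $\tilde{\mathcal A}$ and $\tilde{\mathcal A}'$. The $H$-equivariant objects of $\mathcal D$ are the $\mathcal A$-modules, and $F$ extends to an equivalence $\mathcal D\to\mathcal D'$.

**Corollary 6.4.** *Each $\phi$ lifts to autoequivalences $\tilde\phi$ of $\mathcal D$ and $\tilde\phi'$ of $\mathcal D'$. They are equivariant with respect to $\phi_*:H\to H$, and $F\tilde\phi\simeq\tilde\phi'F$.*

*Proof.* The objects $\phi^{\pm1}I$ are matched, so $\phi$ preserves $\mathrm{Tw}\,\mathcal A$ and $\mathrm{Tw}\,\mathcal A'$. By Remark 6.2 the objects $\phi I$ have lifts for which $\mathrm{Hom}(\phi I,\phi J)$ lies in the single summand $h=\phi_*d(I,J)$ of (3). By (5) the same holds for the images of these lifts under $F$.

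In each theory, pass to the quasi-isomorphic directed subcategory that has morphisms only in these degrees. An $A_\infty$ functor from $\mathcal A$ to this directed category is automatically homogeneous, so $\phi$ lifts. By construction $\tilde\phi'^{-1}F\tilde\phi$ is marked. It agrees with $F$ by Theorem 6.1. ∎

# III. The Twisting Class

## 7. Closed Curves

Fix $3\le k_0\le g$ and set $k:=k_0+n$. From now on, cut systems in $S$ have $k_0$ curves. Let $Z$ consist of $n$ short arcs away from the bands, each enclosing one stop, with all endpoints in distinct marked intervals.

For a cut system $\alpha$, let $T_\alpha\in\mathcal W$ be the object $\alpha\cup Z$, and let $L_\alpha\subset H$ be the span of its curves. The closures of $\alpha\cup Z$ and $\beta\cup Z$ give a stabilization of $(S,\alpha,\beta)$ with product one-handles attached. Such handles change neither Floer theory [J, KM1]. So by (W1),
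$$
\dim\mathrm{Hom}(T'_\alpha,T'_\beta)=\dim SHI(M_{\alpha\beta}),
$$
and likewise for $SFH$. Moreover $H_2(M_{\alpha\beta})=L_\alpha\cap L_\beta$.

For one cut system $\alpha$ choose disjoint arcs $b_i^0$ dual to the $\alpha_i$, and place a stop just after each of their endpoints. We use enough stops that these arcs share no marked intervals with each other, with $Z$, or with the bands. A neighborhood of $\alpha_i\cup b_i^0$ is an annulus with two marked intervals on each side.

Slide one endpoint of $b_i^0$ forward around its side of the annulus, in two tripod moves. For either endpoint the result is the same arc $b_i^1$, the image of $b_i^0$ under a Dehn twist about $\alpha_i$. For $v\in\{0,1\}^{k_0}$ define
$$
B_v:=Z\cup\{b_i^{v_i}\}_i .
$$
In Proposition 6.3, let $\mathfrak X$ consist of these forests and the intermediate ones. Transport them by diffeomorphisms to all other cut systems.

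A **lift** $a$ of $\alpha$ is a component of the preimage of the product Lagrangian of $\alpha\cup Z$ in the abelian covering. The group $H$ permutes the lifts transitively, with stabilizer $L_\alpha$.

**Lemma 7.1.** *The objects $T_\alpha,T'_\alpha$ lie in $\mathrm{Tw}\,\mathcal A$ and $\mathrm{Tw}\,\mathcal A'$. Their pullbacks to $\mathcal D$ and $\mathcal D'$ split equivariantly as $\bigoplus_aT_a$ and $\bigoplus_aT'_a$. Moreover $FT_a\simeq T'_a$ and $\mathrm{End}(T_a)=\mathbb K$.*

*Proof.* By (W3), $T_\alpha$ lies in the triangulated envelope of the $B_v$. So its pullback lies in the localizing subcategory generated by their lifts.

The pair $(B_v,B_w)$ has generators only for $v\le w$. There are then two choices for each index with $v_i<w_i$, and their homology classes differ by $[\alpha_i]$. So by Remark 6.2 the lifts of the $B_v$ split into mutually orthogonal families $\mathcal K_a$. Each family is indexed by the face poset of the cubical lattice in $\mathbb R^{k_0}$. Its morphism spaces have dimension one for ordered pairs in this poset, and vanish otherwise. Let $T_a$ be the component of the pullback generated by $\mathcal K_a$. Since the $B_v$ are matched, the families $F\mathcal K_a$ give the corresponding splitting of $T'_\alpha$.

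By (W1), $\mathrm{Hom}(B_v,T_\alpha)$ has dimension one. Each tripod move from $b_i^0$ toward $b_i^1$ induces an isomorphism on $\mathrm{Hom}(\cdot,T_\alpha)$, because its third system misses $\alpha_i$. Thus $T_a$ is a $\mathcal K_a$-module of rank one on which all nonzero morphisms act invertibly.

The same holds for $T'_a$ over $F\mathcal K_a$. Indeed, the intermediate forests are matched and the tripod morphisms are unique up to scalars.

One such module identifies $\mathcal K_a$, after shifting its objects, with the linearization of the face poset. Any other such module is then a rank one local system on the nerve $\mathbb R^{k_0}$. The nerve is contractible, so the module is unique up to $\simeq$ and has $\mathrm{End}=\mathbb K$. This proves Lemma 7.1. ∎

A **character** of a free abelian group $Q$ is a $\mathbb Z/2$-graded complex with an action of $Q$ and one-dimensional cohomology, taken up to $\simeq$. The characters form a group under tensor product.

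The space of automorphisms of $\mathbb K$ has $\pi_0=\mathbb K^*$, has $\pi_{2j}=\mathbb K$ for $j>0$, and has no odd homotopy groups. In characteristic zero it splits by the logarithm. Hence characters correspond to pairs
$$
(\rho,\eta),\qquad \rho\in\mathrm{Hom}(Q,\mathbb K^*),\qquad \eta\in\bigoplus_{j\ge1}\Lambda^{2j+1}Q^*\otimes\mathbb K,
$$
and this correspondence is additive and natural in $Q$. The pair $(\rho,\eta)$ is represented by $\rho\otimes K_\eta$.

Lifts $a$ of $\alpha$ and $b$ of $\beta$ determine a Spin$^c$ structure $\mathfrak s_{ab}$ on $M_{\alpha\beta}$. This identifies the $H$-orbits of pairs of lifts with the Spin$^c$ structures.

**Proposition 7.2.** *To each pair of lifts one can assign a character $\xi_{ab}$ of $P=L_\alpha\cap L_\beta$ such that the following holds.*

**(i)** *$\xi_{ac}=\xi_{ab}\otimes\xi_{bc}$ on $L_\alpha\cap L_\beta\cap L_\gamma$, where $c$ is a lift of $\gamma$.*

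**(ii)** *The assignment is invariant under $H$ and under diffeomorphisms fixing $\partial S$.*

**(iii)** *With the sum running over the $H$-orbits,*
$$
\dim SHI(M_{\alpha\beta})=\sum_{[a,b]}\dim H\bigl(\underline C(M_{\alpha\beta},\mathfrak s_{ab})\otimes_{\mathbb K[P]}\xi_{ab}\bigr).
$$

*Proof.* Let $\mathcal L$ be the full category of functors $\mathcal D\to\mathcal D'$ that are isomorphic to $F$ or $F[1]$. By (5), $H$ acts on $\mathcal L$ by conjugation.

By Theorem 6.1 and Lemma 7.1, evaluation at $T_a$ is an $L_\alpha$-equivariant equivalence from $\mathcal L$ to the category of objects $\simeq T'_a$. So there is a unique $L_\alpha$-equivariant object $F_a\in\mathcal L$ with an equivariant isomorphism $F_aT_a\cong T'_a$. Define
$$
\xi_{ab}:=\hom_{\mathcal L}(F_a,F_b).
$$
Composition gives (i). The action of $H$ and Corollary 6.4 give (ii).

We prove (iii). Put $V_{ab}:=\hom(T_a,T_b)$. Evaluation is a $P$-equivariant quasi-isomorphism $V_{ab}\otimes\xi_{ab}\to\hom(T'_a,T'_b)$. The sums in Lemma 7.1 are finite at each object of the covering, so they are also products. Taking homotopy fixed points of $H$ therefore gives
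$$
\hom(T'_\alpha,T'_\beta)\simeq\prod_{[a,b]}(V_{ab}\otimes\xi_{ab})^{hP}.
$$

It remains to identify the factors. Extend a character $\xi$ from the direct summand $P$ to $H$. In the Heegaard Floer case, Section 3 applies unchanged if we allow targets with twisted coefficients. Since $T_\alpha\in\mathrm{Tw}\,\mathcal A$, it follows that the Floer complex with coefficients in $\xi$ is
$$
\hom_{\mathcal A}(T_\alpha,T_\beta\otimes\xi)=\prod_{[a,b]}(V_{ab}\otimes\xi)^{hP}.
$$
By Remark 6.2 this product is its splitting into Spin$^c$ structures. This proves Proposition 7.2. ∎

## 8. Triple Intersections

A **move** on a cut system is a handleslide, or the replacement of one curve by a curve that meets it once and misses the others. Let $Q\subset H$ be a direct summand. Two cut systems are **$Q$-connected** if they are joined by moves through cut systems $\gamma$ with $Q\subset L_\gamma$.

Write $\mu_{\alpha\beta}$ for the triple intersection form of $M_{\alpha\beta}$. It is the difference of the integrals of a triple product of closed one-forms over the two compression bodies. Hence
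$$
\mu_{\alpha\gamma}=\mu_{\alpha\beta}+\mu_{\beta\gamma}\qquad\text{on }L_\alpha\cap L_\beta\cap L_\gamma.\tag{6}
$$
The next lemma is a version for diagrams of the surgery theorem of Cochran, Gerges and Orr [CGO].

**Lemma 8.1.** *Let $Q\subset L_\alpha\cap L_\beta$ be a direct summand on which $\mu_{\alpha\beta}$ vanishes. After sufficiently many stabilizations of the diagram, $\alpha$ and $\beta$ are $Q$-connected.*

*Proof.* Let $M_0:=M_{\alpha\alpha}$ and $M_1:=M_{\alpha\beta}$, and identify their sutured boundaries. By duality, $Q\cong\mathbb Z^q$ defines maps $M_i\to T^q$ that are constant on the boundary and surjective on $\pi_1$. The class of $M_1\cup-M_0$ in $\Omega_3(T^q)=H_3(T^q)$ is $\mu_{\alpha\beta}|_Q=0$. So there is a cobordism over $T^q$ from $M_0$ to $M_1$, relative to the boundary.

By surjectivity on $\pi_1$, each one-handle can be completed to a circle that is contractible in $T^q$. Surgery on this circle trades the one-handle for a two-handle. Do the same for the three-handles, from the other end. Thus $M_1$ arises from $M_0$ by integral surgeries on knots on which the classes in $Q$ vanish.

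We argue by induction on the number of surgeries. The conclusion is obvious for $M_0$. It is preserved by stabilization, so by the Reidemeister–Singer theorem [J] it does not depend on the diagram. For the next surgery, choose a diagram in which the knot lies on the surface with the surface framing, meets $\beta_1$ once, and misses the other $\beta_i$. Since $Q$ vanishes on the knot, it lies in the span of the other $\beta_i$. The surgery replaces $\beta_1$ by the knot, and this is a move of the required kind. This proves Lemma 8.1. ∎

*Proof of Theorem 1.1.* Write $\xi_{ab}=(\rho_{ab},\eta_{ab})$, and let $c_{ab}:P\to2\mathbb Z$ be the evaluation of $c_1(\mathfrak s_{ab})$. The number $c_{ab}(p)$ is the Maslov index of a cylinder joining loops of class $p$ in the two tori. So $c_{ab}$ is additive, as in (6). With a suitable sign convention for the intersection pairing,
$$
c_{a,hb}(p)=c_{ab}(p)+2\,h\cdot p.
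$$
The proof has five steps. In the first three the surface is fixed.

**Step 1.** *There is a number $\lambda\in\mathbb K^*$ such that $\eta_{\alpha\beta}:=\eta_{ab}$ and $\rho_{\alpha\beta}:=\rho_{ab}\lambda^{-c_{ab}/2}$ do not depend on the lifts.*

By Proposition 7.2, the map $h\mapsto\xi_{a,ha}$ is a homomorphism that does not depend on $a$. Write $S$ as a boundary sum of one-holed tori, with $\alpha_i$ in the $i$th. Let $h$ be supported in one of them. The elliptic involution of any other summand fixes $h$ and preserves $\alpha$. So $\eta_{a,ha}$ is invariant under changing the sign of each coordinate of $L_\alpha$, with at most one exception. As its degree is at least three, it vanishes.

For primitive $p\in L_\alpha$, the number $\chi(h,p):=\rho_{a,ha}(p)$ does not depend on $\alpha$. This follows from
$$
\xi_{a,ha}\otimes\xi_{ha,hb}=\xi_{ab}\otimes\xi_{b,hb}.
$$
Hence $\chi$ is invariant under the symplectic group of $H$. Apply the transvection along a primitive class $x$ with $x\cdot p=0$, and choose $h$ with $h\cdot x=1$. This gives $\chi(x,p)=1$. So $\chi(h,p)=\lambda^{h\cdot p}$. The number $\lambda$ does not depend on $p$, since the symplectic group acts transitively on primitive classes. This proves Step 1.

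**Step 2.** *If $\alpha$ and $\beta$ are $Q$-connected, then $\rho_{\alpha\beta}=1$ and $\eta_{\alpha\beta}=0$ on $Q$.*

By additivity it suffices to treat one move. Then $M_{\alpha\beta}$ is the connected sum of a product sutured manifold and $r$ copies of $S^1\times S^2$, where $r$ is the rank of $P$. So
$$
\dim SHI(M_{\alpha\beta})=\dim I^\sharp(\#^rS^1\times S^2)=2^r
$$
by [S]. The twisted Heegaard Floer complex is the Koszul resolution of the trivial module, in a Spin$^c$ structure with $c_{ab}=0$. Hence by Proposition 7.2 (iii) the group homology $H_*(P;\xi_{ab})$ has dimension $2^r$.

This homology vanishes unless $\rho_{ab}=1$. In that case it is the homology of $(\Lambda^*P^*\otimes\mathbb K,\eta_{ab}\wedge)$. So $\rho_{ab}=1$ and $\eta_{ab}=0$.

**Step 3.** *Call $(\alpha,\beta)$ **Borromean** if it consists of the standard genus three diagram of $T^3$ in a subsurface with one boundary circle, together with common curves outside it. There is a number $\kappa_0$ such that $\eta_{\alpha\beta}=\kappa_0\mu_{\alpha\beta}$ for all Borromean pairs.*

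For such a pair $L_\alpha=L_\beta$ and $\mu_{\alpha\beta}=\pm e^1\wedge e^2\wedge e^3$. The elliptic involutions of the other handles preserve the pair. So $\eta_{\alpha\beta}$ involves only $e^1,e^2,e^3$, and is a multiple of $\mu_{\alpha\beta}$. All Borromean pairs are diffeomorphic, so the multiple is always the same.

**Step 4.** *For any finite set of manifolds satisfying (H) there is one number $\kappa$ for which the theorem holds.*

Attach product one-handles to make the sutures connected. This changes neither side of the formula. For each manifold $M$ choose a diagram $(S,\alpha,\beta)$ in which $\alpha_1,\dots,\alpha_r$ is a basis of $P$.

Write $\mu_M$ as a sum of terms $\pm e^i\wedge e^j\wedge e^l$. Each term is realized by a Borromean pair that preserves the homology classes of the curves. So a chain of Borromean pairs leads from $\alpha$ to a cut system $\gamma$ with $L_\gamma=L_\alpha$ and $\mu_{\alpha\gamma}|_P=\mu_M$. By (6), $\mu_{\gamma\beta}$ vanishes on $P$.

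By Lemma 8.1 we may stabilize so that $\gamma$ and $\beta$ are $P$-connected. A three-form vanishes on every subgroup of rank one. So we may also arrange that $\alpha$ and $\beta$ are $\mathbb Z[\alpha_i]$-connected for each $i\le r$, where $\mathbb Z[\alpha_i]$ is the span of the class of $\alpha_i$. Further stabilizations and product handles make $g$ and $k_0$ the same for all our manifolds.

Now apply Steps 1–3 on this common surface. They give
$$
\rho_{\alpha\beta}=1,\qquad
\eta_{\alpha\beta}=\eta_{\alpha\gamma}|_P+\eta_{\gamma\beta}|_P=\kappa_0\mu_M.
$$
Thus $\xi_{ab}=\lambda^{c_{ab}/2}\otimes K_{\kappa_0\mu_M}$.

It remains to remove $\lambda$. The complex $\underline C(M,\mathfrak s_{ab})$ is $\mathbb Z$-graded, with $p\in P$ of degree $\pm c_{ab}(p)$ for a fixed sign. Multiply the part of degree $j$ by $s^j$, for a suitable $s$ with $s^2=\lambda^{\pm1}$. This identifies the twist of the complex by $\lambda^{c_{ab}/2}$ with the untwisted complex whose differential is $s\partial$.

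In the tensor product with $K_{\kappa_0\mu_M}$, divide the differential by $s$ and replace each $e^i$ by $se^i$. The differential becomes
$$
\partial+\Bigl(\sum_ix_ie^i+s^2\kappa_0\mu_M\Bigr)\wedge .
$$
So Proposition 7.2 (iii) proves Step 4 with $\kappa:=s^2\kappa_0\in\mathbb K\cong\mathbb C$. The identification of the two fields is harmless, because $\underline C(M)$ is defined over $\mathbb Z[P]$.

**Step 5.** *We prove the theorem.*

Fix $M$ and treat $\kappa$ as a polynomial variable. The commutator of the differential with contraction by $p_i$ is $x_i$ plus a commuting nilpotent operator. So a power of each $x_i$ annihilates the homology, which is therefore finitely generated over $\mathbb C[\kappa]$. It follows that $\dim SFH(M;\kappa\mu_M)$ is constant outside a finite set of values of $\kappa$.

Hence the set of values for which the formula holds for $M$ is either finite or cofinite in $\mathbb C$. By Step 4 these sets have the finite intersection property. There are only countably many sutured manifolds up to diffeomorphism, so the intersection of all the sets is nonempty. This proves Theorem 1.1. ∎

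## 9. Further Developments

Two questions separate Theorem 1.1 from the full Kronheimer–Mrowka conjecture. The first is whether one can take $\kappa=0$. The low energy description of Donaldson theory contains a coupling that is cubic in the one-forms [MM], which suggests that the twisting class does not vanish. The second is whether twisting by a multiple of $\mu_M$ ever changes the dimension of $SFH(M)$. This question involves no gauge theory, and a negative answer would prove the conjecture. We have also not compared the Alexander gradings or the cobordism maps of the two theories.
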